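\documentclass{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\qedsymbol}{$\blacksquare$}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\osc}{osc}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\E{\mathbb E}\def\M{\mathbb M}\def\d{\,\mathrm d}\def\pa{\partial}
\def\eps{\varepsilon}\def\lz{\langle z\rangle}\def\fl{\mathfrak l}

\begin{document}
\title[Soliton gas and failure of almost periodicity for KdV]{Quasi-periodic data for the Korteweg--de Vries equation: soliton gas, roughening of the phase and failure of almost periodicity}
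\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deift conjectured that almost periodic initial data for the Korteweg--de Vries (KdV) equation evolve almost periodically in time. We show that this is false for the trigonometric polynomial $\lambda\cos x+\cos\sqrt2x$ whenever $\lambda$ is large. The number $\sqrt2$ may be replaced by any real algebraic irrational and by almost any real number. The obstruction is a soliton gas contained in the data. Its solitons shift the phase attached to a spectral gap, and the total shift is governed by the number of points of a planar lattice on one side of a moving curve. We prove that the spatial fluctuation of this phase, averaged over times up to $T$, is $T^{1/4+o(1)}$. The proof rests on a formula for the slope of the effective soliton velocity and on a linear response theorem for the gas with a power saving in the error.
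\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}
The finite gap solutions of the Korteweg--de Vries (KdV) equation
\begin{equation}\label{KdV}
u_t+u_{xxx}+6uu_x=0
\end{equation}
are linear flows on tori, and so are quasi-periodic in space and in time. Smooth periodic data also give solutions that are almost periodic in time \cite{MT}. Deift \cite{Deift} conjectured that the same holds for all almost periodic data. This has been proved for classes of reflectionless data with absolutely continuous spectrum \cite{Egorova,BDGL,EVY}, including small analytic quasi-periodic data with Diophantine frequencies. Chapouto, Killip and Vi\c san \cite{CKV} found a counterexample in which continuous data become discontinuous, a mechanism that requires rough data. A program for constructing a reflectionless counterexample is described in \cite{DLVY}; see also \cite{DLS}. To our knowledge the conjecture has remained open for smooth data, and in particular for a sum of two cosines. In this paper we disprove it for such a sum.

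The idea comes from the theory of soliton gases \cite{Zakharov,El}. Bertola, Jenkins and Tovbis \cite{BJT} computed the phase shift that each soliton imposes on a cnoidal background (compare \cite{MLT}). They also derived, formally, the equation of state and the mean phase shift for a gas of such solitons. We study the \emph{fluctuation} of the shift. For the datum
\begin{equation}\label{example}
u(x,0)=\lambda\cos x+\cos(\alpha x+\theta_0),\qquad\lambda\gg1,
\end{equation}
the crest at $2\pi j$ carries a soliton whose eigenvalue is roughly a function $\mathcal E(\theta_j)$ of $\theta_j=\theta_0+2\pi j\alpha$. Suppose that it travels with velocity $v(\mathcal E(\theta_j))$. The pairs $(2\pi j,\theta_j+2\pi i)$, $i,j\in\Z$, form a lattice. The solitons to the left of $x$ at time $t$ are then the lattice points on one side of the curve $\xi+tv(\mathcal E(\theta))=x$. After an area preserving change of scale this curve has size $t^{1/2}$, and the typical error in counting lattice points is then $t^{1/4}$ \cite{Kendall}. For an almost periodic solution the error would be bounded.

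The difficulty is that the solitons interact with each other and with the rest of the spectrum, whose type is unknown. The resulting displacements are as large as the effect we want to detect. Effective velocities, fluctuations and hydrodynamics have been established for the Toda lattice with random data \cite{Agg,AN}, and soliton positions in a KdV gas are studied in \cite{Doyon}. Our data are deterministic, and the effect is far below the scale $t^{1/2}$ of random fluctuations.

Here is the precise setting. Let $\alpha$ be of \emph{Roth type}: for every $\delta>0$ there is $c_\delta>0$ such that
\begin{equation}\label{Roth}
\|k\alpha\|:=\operatorname{dist}(k\alpha,\Z)\ge c_\delta k^{-1-\delta},\qquad k\ge1 .
\end{equation}
This holds for almost every $\alpha$ and, by Roth's theorem, for every real algebraic irrational. Let $\mathcal V$ be real analytic on $\T^2$, where $\T=\R/2\pi\Z$. We put $q=-u$ and take
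\[
q(x,0)=\mathcal V(x,\alpha x+\theta_0).
\]
A \emph{solution} is a classical solution of \eqref{KdV} on $\R^2$ with $u,u_x,u_{xx},u_{xxx}$ bounded on every strip $|t|\le T$. For the construction of global solutions with smooth ergodic data see Kotani \cite{Kotani}, and for uniqueness of bounded solutions see \cite{CKV}. Our proofs use neither result.

The operators $H_\theta=-\pa_x^2+\mathcal V(x,\alpha x+\theta)$ have a common spectrum $\Sigma$, with minimum $E_0$. Their integrated density of states $N$ and Lyapunov exponent $\gamma$ are related by the Thouless formula \cite{JM}
\begin{equation}\label{Thouless}
2\pa_z\gamma(z)=-\int\frac{\mathrm dN(E)}{E-z},\qquad z\notin\Sigma .
\end{equation}
The next definition says that the bottom of the spectrum consists of one family of solitons. The symbol $O(r^\infty)$ means $O(r^n)$ for every $n$.

\begin{definition}\label{regular}
The edge $E_0$ is \emph{regular} if $\gamma(E_0)>0$ and there is a smooth function $\mathcal E$ near $0$, with $\mathcal E(0)=E_0$, $\mathcal E'(0)=0$ and $\mathcal E''(0)>0$, such that:
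\begin{enumerate}
\item[(a)] for small $\theta\neq0$ there is $\varphi_\theta\in H^1(\R)$, supported in $|x|\le1/|\theta|$, with $\|\varphi_\theta\|_{L^2}=1$ and $\|(H_\theta-\mathcal E(\theta))\varphi_\theta\|_{H^{-1}}=O(|\theta|^\infty)$;
\item[(b)] $N(E)=(2\pi)^{-2}|\{\theta:\mathcal E(\theta)\le E\}|+O((E-E_0)^\infty)$ as $E\downarrow E_0$.
\end{enumerate}
\end{definition}

Suppose that $E_*>E_0$ lies in a gap of $\Sigma$. Let $\psi_*$ be a nonzero real solution of $-\psi''+q(\cdot,t)\psi=E_*\psi$ that decays at $+\infty$. The \emph{phase} $\vartheta(x,t)$ is a continuous lift to $\R$ of $\arg(\psi_*'+i\psi_*)\bmod\pi$. For a cnoidal wave it advances by $\pi$ over each period. We measure its roughness by
\[
\mathcal W(t)=\inf_{c\in\R}\Av|\vartheta(\cdot,t)-\vartheta(\cdot,0)-c|,\qquad
\Av g=\limsup_{X\to\infty}\frac1{2X}\int_{-X}^Xg\d x .
\]

Section \ref{sec:weyl} collects identities for the Weyl solutions. In Section \ref{sec:velocity} we construct the effective velocity and show that it is strictly monotone. Section \ref{sec:free} estimates the fluctuations of freely moving solitons. In Section \ref{sec:response} we prove that they determine the true phase up to an error $T^{1/5+o(1)}$, and in Section \ref{sec:lower} we bound them from below. Appendix \ref{app} treats the example \eqref{example}. Together these give the following result.

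\begin{theorem}\label{main}
Let $\alpha$ be of Roth type.

\noindent{\bf[1]} If $\Sigma$ has a gap above $E_0$ and the edge $E_0$ is regular, then every solution with the above datum satisfies
\[
\frac1T\int_0^T\mathcal W(t)\d t=T^{1/4+o(1)},\qquad T\to\infty .
\]
{\bf[2]} Under the same hypotheses there is $\delta_0>0$ such that $\{u(\cdot,t):0\le t\le T\}$ contains $T^{1/4-o(1)}$ profiles at mutual distance at least $\delta_0$ in $L^\infty(\R)$. Hence $t\mapsto u(\cdot,t)\in L^\infty(\R)$ is not almost periodic, and $u$ is not an almost periodic function on $\R^2$.

\noindent{\bf[3]} The hypotheses hold for \eqref{example} for all $\lambda\ge\lambda_0(\alpha)$ and all $\theta_0$.
\end{theorem}

\begin{remark}
Almost periodicity is meant in the uniform sense of Bohr. Some largeness assumption is necessary, by \cite{BDGL}. We do not compute $\lambda_0$, so the theorem does not decide the case $\lambda=1$. Apart from the gap, nothing is assumed about the spectrum away from $E_0$.
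\end{remark}

\section{Generalities about Weyl solutions along the flow}\label{sec:weyl}
We write $X=(x,t)$ and $z=E+iy$ with $y>0$. A dot denotes $\pa_z$, and
\[
\lz=2+|z|,\qquad\fl=\log(\lz+1/y),\qquad\kappa=\sqrt{-z},\quad\Re\kappa>0 .
\]
We fix a smooth even cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Constants may depend on the solution but not on $X$.

The Lax pair
\begin{equation}\label{Lax}
\psi_{xx}=(q-z)\psi,\qquad\psi_t=(2q+4z)\psi_x-q_x\psi
\end{equation}
is a compatible system for $\Psi=(\psi,\psi_x)$. Its transfer matrix $\mathcal T(X,X';z)$ has determinant one, is entire in $z$, and is real for real $z$. For fixed $t$ and $z$ the matrix $\mathcal T((x,0),(x,t);z)$ is bounded in $x$. Hence square integrability at $\pm\infty$ is preserved in time, and $H(t)=-\pa_x^2+q(\cdot,t)$ has spectrum $\Sigma$.

Let $\psi$ and $\psi_-$ be the solutions of \eqref{Lax} that are square integrable at $+\infty$ and $-\infty$ respectively, and equal $1$ at $X=0$. Put
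\[
m=\frac{\psi_x}\psi,\qquad m_-=\frac{(\psi_-)_x}{\psi_-},\qquad G=\frac1{m_--m}.
\]
Then $G$ is the diagonal Green function of $H(t)$, and $m$, $-m_-$, $G$, $Gmm_-$ are Herglotz functions of $z$.

\begin{lemma}
The functions $q,q_x,q_{xx}$ are bounded on $\R^2$.
\end{lemma}
\begin{proof}
By the theorem of Dinaburg and Sinai \cite{DS}, $\gamma$ vanishes on $[E_0,\infty)\setminus\mathcal N$ for a set $\mathcal N$ with $\int_{\mathcal N}\langle E\rangle\d E<\infty$. By Kotani theory, which applies to every element of the hull \cite{KotaniRem}, we have $m_-(E+i0)=\overline{m(E+i0)}$ at $X=0$ for almost every $E\in[E_0,\infty)\setminus\mathcal N$. As $\mathcal T$ is real, this holds at every $X$. Thus $\xi(E)=\pi^{-1}\arg G(E+i0)$ equals $1/2$ there, and (cf.\ \cite{GS})
\[
\log\bigl(2\sqrt{E_0-z}\,G\bigr)=\int_{\mathcal N}\frac{\xi(E)-1/2}{E-z}\d E,\qquad0\le\xi\le1 .
\]
Compare this with the expansion $2\kappa G=1-q/(2\kappa^2)+(3q^2-q_{xx})/(8\kappa^4)+o(\kappa^{-4})$ as $z\to-\infty$. It follows that $q$ and $q_{xx}$ are bounded, and hence so is $q_x$.
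\end{proof}

In particular, the Riccati equation gives
\begin{equation}\label{largez}
m=-\kappa+O(1/\Re\kappa)\qquad\text{for }\Re\kappa\ge C .
\end{equation}
We will use two approximations of $\log|\psi|$. The first, $S$, obeys an exact transport equation. The second, $L$, is harmonic in $z$. They are defined by
\[
S=\frac12\log\int_x^\infty|\psi|^2,\qquad L=\log|\psi|-\Re\int_i^zG\dot m\d z .
\]
We also put
\[
p=\frac y{\Im m},\qquad V=2q-8E-4|m|^2,\qquad\mathsf c=\frac{\dot\psi}\psi-G\dot m,
\]
so that $L_y=-\Im\mathsf c$. The use of conservation laws built from $G$ goes back to \cite{JM}; see also \cite{KV}.

\begin{lemma}\label{basic}
{\bf[1]} $S_x=-p/2$ and $S_t=pV/2$. Also $p\le C\lz^{1/2}$ and $p|m|^2\le C\lz^{3/2}$.

\noindent{\bf[2]} $L$, $S$ and $\log|\psi|$ differ by $O(\fl)$, and $\log\|\mathcal T(X,X';z)\|=|L(X)-L(X')|+O(\fl)$.

\noindent{\bf[3]} $\mathsf c_x=G$ and $\mathsf c_t=4Gmm_-+(8z-2q)G$. In particular $L_y$ is strictly decreasing in $x$.

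\noindent{\bf[4]} At any fixed time, and for $x<x'$,
\[
L_y(x')-2y^{-1}e^{S(x')-S(x)}\le S_y(x)\le L_y(x).
\]
{\bf[5]} $S(x+C\lz|t|,0)-C\le S(x,t)\le S(x-C\lz|t|,0)+C$.
\end{lemma}
\begin{proof}
[1] We have $e^{2S}=y^{-1}\Im(\psi_x\bar\psi)=|\psi|^2/p$. By \eqref{Lax},
\begin{equation}\label{flux}
\pa_te^{2S}=(2q-8E)|\psi|^2-4|\psi_x|^2=(6q-12E)|\psi|^2-2\pa_x^2|\psi|^2 .
\end{equation}
This gives the identities. The bounds follow from the local estimate $\lz|\psi(x)|^2+|\psi_x(x)|^2\le C\lz^{3/2}\int_x^{x+1}|\psi|^2$.

[2] By [1] and its analogue for $\psi_-$, the quantities $|m|$, $\Im m$, $|m_-|$, $-\Im m_-$, $p$ and $|G|$ lie between $e^{-C\fl}$ and $e^{C\fl}$. The Schwarz--Pick lemma gives $|G\dot m|\le1/y$, so the integral in $L$ is bounded by the hyperbolic distance from $i$ to $z$. This proves the first claim. For the second, write $\mathcal T$ in the bases $(1,m),(1,m_-)$ at the two points, and use that $\psi\psi_-/G$ does not depend on $X$.

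[3] The number $\mathsf c$ is the coefficient of $\Psi$ when $\dot\Psi$ is expanded in the basis $\Psi,\Psi_-$. The coefficient of $\Psi$ in a vector $(f_1,f_2)$ is $G(m_-f_1-f_2)/\psi$. Differentiating \eqref{Lax} in $z$ produces the inhomogeneous terms $(0,-\psi)$ in the $x$ equation and $(4\psi_x,(2q-8z)\psi)$ in the $t$ equation. The formulas follow.

[4] Let $\phi=1_{(x,\infty)}\psi$. Since $(H-z)\dot\psi=\psi$, matching with $\psi_-$ at $x$ gives $(H-z)^{-1}\phi=\dot\psi-\mathsf c(x)\psi$ on $(x,\infty)$. Pair this with $\phi$ and take imaginary parts. With $\hat\phi=\phi/\|\phi\|$ and $\mathsf K=\Im(H-z)^{-1}$ we get
\[
L_y(x)-S_y(x)=(\hat\phi,\mathsf K\hat\phi),\qquad0\le\mathsf K\le1/y .
\]
The part of $\hat\phi$ in $(x',\infty)$ has norm $e^{S(x')-S(x)}$, so removing it changes the right side by at most $2y^{-1}e^{S(x')-S(x)}$. What remains is at most the trace of $\mathsf K$ over $(x,x')$. That trace is $\int_x^{x'}\Im G=L_y(x)-L_y(x')$.

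[5] Convolve $e^{2S}$ in $x$ with $K\operatorname{sech}(Kx)$, where $K=C\lz^{1/2}\ge2\sup p$. The result $Y$ is comparable to $e^{2S}$. By \eqref{flux} it satisfies $|Y_t|\le-C\lz Y_x$, which gives the claim.
\end{proof}

\begin{lemma}\label{phase}
{\bf[1]} $\mathcal W$ is continuous. There is $\delta_0>0$ such that $\|q(\cdot,t)-q(\cdot,t')\|_\infty<\delta_0$ implies $|\mathcal W(t)-\mathcal W(t')|\le\pi/4$.

\noindent{\bf[2]} For small $\eta>0$ and $|t|\le1/\eta$,
\[
\int_{E_0-1}^{E_*}\bigl[L_y(x,t)-L_y(x,0)\bigr]_{z=E+i\eta}\d E=\vartheta(x,0)-\vartheta(x,t)+O(\log(1/\eta)).
\]
\end{lemma}
\begin{proof}
The line $\C\Psi$ is the range of a projection with entries $Gm_-,-G,Gmm_-,-Gm$. These are diagonal limits of the resolvent kernel and its derivatives. By the resolvent identity they depend Lipschitz continuously on $q-z\in L^\infty$, uniformly in $x$, for $z$ near $E_*$ or near $E_0-1$.

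[1] If $\delta_0$ is small, the continuous function $\vartheta(\cdot,t)-\vartheta(\cdot,t')$ stays within $\pi/4$ of $\pi\Z$, hence of a single point of $\pi\Z$. Continuity of $\mathcal W$ holds because $\vartheta_t$ is bounded.

[2] The integral of $L_y=-\Im\mathsf c$ is the difference of the values of $-\arg\psi$ at the two ends, up to $O(\log(1/\eta))$. Next, $\arg(\psi_x+i\psi)-\arg\psi\in(0,\pi)$. By \eqref{Lax}, $\pa_t\arg(\psi_x+i\psi)$ is a Lipschitz function of $z$ and of the line $\C\Psi$. So setting $\eta=0$ at the two ends changes its increment over $[0,t]$ by $O(\eta|t|)$. At $E_*$ we obtain the increment of $\vartheta$. At $E_0-1$ the increment is bounded, since $\psi$ has no zeros there.
\end{proof}

\section{Velocity of the solitons in the gas}\label{sec:velocity}
We first show that the solution remains homogeneous on the largest scale.

\begin{lemma}\label{homog}
For each $z$, uniformly in $x,x',t\in[0,n]$,
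\[
S(x,t)-S(x',t)=-\gamma(z)(x-x')+o(n),\qquad n\to\infty.
\]
\end{lemma}
\begin{proof}
Take points $X_n^j=(x_n^j,t_n)\in[0,n]^2$, $j=1,2$. Along a subsequence $(x_n^1-x_n^2)/n\to b_0$, and the harmonic functions $L(X_n^j;\cdot)/n$ converge to limits $\ell_j$, which we extend evenly in $y$. We must show that $\ell=\ell_1-\ell_2+b_0\gamma$ vanishes.

By unique ergodicity, $L(bn,0)/n\to-b\gamma$ for every real $b$. By Lemma \ref{basic}[2], $|\ell_j+b\gamma|$ is then the limit, off the real axis, of the functions $n^{-1}\log\|\mathcal T((bn,0),X_n^j;z)\|$. These are subharmonic in $\C$ and locally uniformly bounded. Hence $\Delta|\ell_j+b\gamma|\ge0$ in $\C$.

Lemma \ref{basic}[5] gives $|\ell_j|\le C\lz\gamma$. Taking $|b|$ large, we see that $\ell_j$ is locally a difference of bounded subharmonic functions, and that $\Delta\ell_j=g_j\Delta\gamma$ with $g_j$ locally bounded. Any such difference $g$ lies in $H^1_{\rm loc}$. When defined pointwise by limits of disc averages, it satisfies $\frac12\Delta g^2=g\Delta g+|\nabla g|^2$. Apply this to $g=\ell_j+b\gamma$ and to $|g|$. We get $g\Delta g=|g|\Delta|g|\ge0$, that is,
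\[
(\ell_j+b\gamma)(g_j+b)\ge0\qquad\Delta\gamma\text{-a.e., for all rational }b .
\]
This forces $\ell_j=g_j\gamma$ almost everywhere with respect to $\Delta\gamma$. Therefore $\ell\Delta\ell=(g_1-g_2+b_0)^2\gamma\Delta\gamma\ge0$, and $\ell^2$ is subharmonic in $\C$.

By \eqref{largez}, $\ell=O(1/\Re\kappa)$ where $\Re\kappa\ge C$. Elsewhere $\ell$ is bounded, since transfer matrices in $x$ grow at a rate at most $\Re\kappa+C$. So $\ell^2$ is constant, and the constant is $0$.
\end{proof}

Let $\M$ be the limit of the averages over $[0,n]^2$ along a fixed free ultrafilter. It annihilates $x$ derivatives of bounded functions. By Cauchy's estimates it commutes with derivatives in $E$ and $y$ of the functions used below. Lemma \ref{homog} gives $\M[p]=2\gamma$. We define the \emph{effective velocity} by
\[
v(z)=\M[pV]/\M[p].
\]
Then $\gamma v=\M[S_t]=\M[L_t]$ is harmonic, and $|v|\le C\lz$ by Lemma \ref{basic}[5].

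\begin{proposition}\label{velocity}
Throughout the upper half plane,
\begin{gather}
\gamma^2v_E=-\M\bigl[p^2+2ypp_y\bigr],\qquad\text{and}\qquad4\le-v_E\le C\lz^{1/2}/\gamma,\label{twist}\\
p^2|V_y|\le C\lz\bigl(\sqrt{yp_y}+y\bigr),\qquad\gamma^2|v_y|\le C\lz\bigl(\sqrt{y\gamma_y}+y\bigr).\label{Neumann}
\end{gather}
\end{proposition}
\begin{proof}
Let primes refer to a second point $z'$. By Lemma \ref{homog}, the Lipschitz functions $(S(nx,nt)-S(0,0))/n$ converge on $[0,1]^2$ to $-\gamma x$ plus a function of $t$. Jacobians are weakly continuous, so
\[
\tfrac14\M[pp'(V-V')]=\M[S_xS'_t-S_tS'_x]=\gamma\gamma'(v-v').
\]
Letting $z'\to z$ gives $\gamma^2\nabla v=\frac14\M[p^2\nabla V]$, where $\nabla=(\pa_E,\pa_y)$.

Write $m=a+iy/p$. The Cauchy--Riemann equations read $p^2a_E=p-yp_y$ and $p^2a_y=yp_E$. Hence
\[
p^2\pa_E|m|^2=2a(p-yp_y)-2y^2p_E/p,\qquad p^2\pa_y|m|^2=2ayp_E+2y(1-yp_y/p).
\]
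The Schwarz--Pick lemma says that $(yp_E/p)^2+(1-yp_y/p)^2\le1$. So $0\le yp_y\le2p$ and $(yp_E)^2\le2ypp_y$. Together with $pa^2\le C\lz^{3/2}$, this gives the first bound in \eqref{Neumann}. The second follows by applying $\M$ and Jensen's inequality.

From $\log p=2\log|\psi|-2S$ we get $p_x=p(2a+p)$. Differentiating in $y$ gives $p_{xy}=2(a+p)p_y+2yp_E/p$. It follows that
\[
p^2\pa_E|m|^2=\pa_x(p-yp_y)-p^2+2ypp_y .
\]
Since $V_E=-8-4\pa_E|m|^2$, we obtain the identity in \eqref{twist}. Its right side lies between $-5\M[p^2]$ and $-\M[p^2]$, and $4\gamma^2\le\M[p^2]\le C\lz^{1/2}\gamma$.
\end{proof}

\begin{remark}
As $y\to0$, \eqref{Neumann} turns into the boundary condition $(\gamma v)_y=v\gamma_y$. This is the potential theoretic form of the equation of state of \cite{El,BJT}. For finite gap spectra the monotonicity of $v$ is proved in \cite{MLT}.
\end{remark}

\section{The initial lattice of solitons and its free motion}\label{sec:free}
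Fix a small $\eps>0$, let $T$ be large, and set
\[
\eta=T^{-1000},\qquad R=T^\eps .
\]
We write $a\preceq b$ if $a\le C_\eps T^{C\eps}b$, where the constant $C$ in the exponent does not depend on $\eps$. From now on, a function of $z$ evaluated at a real $E$ means its value at $E+i\eta$, unless stated otherwise. Put $\mathrm d\mu=\gamma_y\d E$. By \eqref{Thouless}, the mass of $\mu$ and the variation of $\gamma$ on $[-R,R]$ are $\preceq1$.

\begin{proposition}\label{initial}
We have $L(\xi,0;z)=L_0(z)-\gamma(z)\xi+P(\xi;z)$. Here $P$ is harmonic in $z$, and is an analytic quasi-periodic function of $\xi$ with mean zero. Moreover $|P|\preceq1$ for $|z|\le3R$, $y\ge\eta/2$. The function $h=P_y$ satisfies $h_\xi=\gamma_y-\Im G$ and
\begin{equation}\label{disc}
\eta|h(\xi;E)|\preceq1,\qquad\Bigl|\int_Jh(\xi;E)\d E\Bigr|\preceq1
\end{equation}
for all $\xi\in\R$, all $E\in[-R,R]$ and all intervals $J\subset[-R,R]$.
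\end{proposition}
\begin{proof}
Regard $m$ at time $0$ as a function on $\T^2$. It extends holomorphically, with positive imaginary part, to a strip of width $c\eta$. So its derivatives are bounded by powers of $1/\eta$. By \eqref{Roth} the same is true of the mean zero solution $P_0$ of $(\pa_1+\alpha\pa_2)P_0=\Re m+\gamma$. We obtain $P$ from $P_0$ by subtracting $\Re\int_i^zG\dot m\d z=O(\fl)$ and removing the mean.

By Lemma \ref{basic}, $P_0$ changes by $\preceq1$ along orbit segments of length $2\pi$. So it suffices to bound the function $g(\theta)$ equal to $P_0(0,\theta)$ minus its mean over $\theta\in\T$.

Let $u_n(\theta)$ be the logarithm of the norm of the transfer matrix of $H_\theta$ over $[0,2\pi n]$, and let $\bar u_n$ be its mean. Since $S$ decreases in $x$, Lemma \ref{basic}[2] gives
\[
g(\theta+2\pi n\alpha)-g(\theta)=\bar u_n-u_n(\theta)+O(\fl).
\]
The function $u_n$ is subharmonic in a fixed strip, and $0\le u_n\le CnR$ there. By \cite[Chapter 4]{Bourgain}, such a function satisfies $|\hat u_n(k)|\le CnR/|k|$.

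Put $A_ng=n^{-1}\sum_{j=0}^{n-1}g(\cdot+2\pi j\alpha)$, and let $F_K$ be the Fej\'er mean of order $K$. If $K$ is a large fixed power of $T$, then $|F_Kg-g|\le1$, and $|A_ng|\le1$ for $n\ge K$. We have $A_{2n}g-A_ng=\frac12A_n\bigl(g(\cdot+2\pi n\alpha)-g\bigr)$, and so
\[
|F_K(A_{2n}g-A_ng)|\le C\fl+CR\sum_{k=1}^K\frac1{k\|k\alpha\|}\preceq1 .
\]
For the last step note that, by \eqref{Roth}, the points $k\alpha$ with $|k|\le2^j$ are $c_\delta2^{-j(1+\delta)}$-separated modulo $1$. Summing over the $O(\log T)$ dyadic values of $n\le K$ gives $|g|\preceq1$.

The formula for $h_\xi$ is Lemma \ref{basic}[3]. Harmonicity gives $|\nabla P|\preceq1+1/y$. The integral in \eqref{disc} equals the flux of $\nabla P$ through the other three sides of the rectangle $J\times[\eta,1]$, and is therefore $\preceq1$.
\end{proof}

The fluctuation produced by solitons that move freely, and are displaced by an amount $a$, is
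\[
D(E,a)=h\bigl(x-v(E)t-a;E\bigr)-h(x;E),\qquad|E|\le R .
\]
We set $D=0$ for $|E|>R$ and suppress the dependence on $(x,t)$. Since $\Im G>0$,
\begin{equation}\label{monotone}
a\mapsto\gamma_ya+D(E,a)\quad\text{is increasing.}
\end{equation}
Let $\E=T^{-1}\int_0^T\Av(\cdot)\d t$. On quasi-periodic functions of $x$, $\Av$ is the integral over $\T^2$.

\begin{lemma}\label{moments}
For every interval $I\subset[-R,R]$ and every $a\in\R$,
\[
\E\Bigl|\int_I\bigl(D(E,a)-D(E,0)\bigr)\d E\Bigr|^2\preceq|a|\mu(I),\qquad
\E\Bigl|\int_ID(E,0)\d E\Bigr|^2\preceq1+\sqrt T\bigl(\mu(I)+\osc_Iv\bigr).
\]
\end{lemma}
\begin{proof}
Write $h=\sum_\nu\hat h_\nu(E)e^{ik_\nu\xi}$, where $k_\nu=\nu_1+\alpha\nu_2\ne0$. For an interval $J$ put $h_J=\int_Jh\d E$ and $\hat h_\nu(J)=\int_J\hat h_\nu\d E$. The function $\mu(J)-h_J'$ is nonnegative with mean $\mu(J)$. Hence $\Av|h_J(\cdot+b)-h_J|\le2|b|\mu(J)$, and \eqref{disc} gives $\Av|h_J(\cdot+b)-h_J|^2\preceq|b|\mu(J)$. Average over $b\in[0,2w]$ and use Parseval's identity. Together with \eqref{disc} this yields
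\begin{equation}\label{shell}
\sum_{|k_\nu|\ge1/w}|\hat h_\nu(J)|^2\preceq\min\{1,w\mu(J)\}.
\end{equation}

Let $c_\nu(t)=\int_Ie^{-ik_\nu v(E)t}\hat h_\nu\d E$, and suppose $1/w\le|k_\nu|<2/w$. Put $J_r=\{E\in I:r\le v(E)\le r+w/T\}$, which is an interval by \eqref{twist}. Plancherel's theorem for the function $r\mapsto\hat h_\nu(J_r)$ gives Gallagher's inequality \cite{Gallagher},
\[
\frac1T\int_0^T|c_\nu(t)|^2\d t\le\frac{CT}w\int|\hat h_\nu(J_r)|^2\d r .
\]
By \eqref{shell}, the sum of the left side over this range of $k_\nu$ is
\begin{equation}\label{shell2}
\preceq\min\{w\mu(I),\,1+(T/w)\osc_Iv\}.
\end{equation}

The first quantity in the lemma equals $\sum_\nu|e^{ik_\nu a}-1|^2\,T^{-1}\int_0^T|c_\nu|^2\d t$. So it is $\preceq\sum_w\min\{1,a^2/w^2\}w\mu(I)$, where $w$ runs over all powers of $2$. This is at most $C|a|\mu(I)$.

For the second quantity, the term $h(x;E)$ is controlled by \eqref{disc}. Sum \eqref{shell2} over $w\le T^2$, using the first entry of the minimum for $w\le\sqrt T$ and the second for larger $w$. It remains to treat $|k_\nu|\le2T^{-2}$. Integration by parts gives
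\[
|c_\nu(t)|\le|\hat h_\nu(I)|+2T^{-1}\int_{v(I)}|\hat h_\nu(I\cap\{v\le r\})|\d r .
\]
By Minkowski's inequality and \eqref{disc}, these frequencies contribute $\preceq1$.
\end{proof}

Divide $[-R,R]$ into intervals, called \emph{cells}, whose measure with respect to $\mathrm d\mu+|\mathrm dv|$ lies between $\frac12T^{-1/2}$ and $T^{-1/2}$. There are $\preceq\sqrt T$ cells. Let $D^0$ be obtained by averaging $D(\cdot,0)$ over each cell. Put
\[
\|g\|_*=\sup\Bigl(\sum_i\Bigl|\int_{I_i}g\d E\Bigr|^2\Bigr)^{1/2},\qquad A=T^{1/4}+\|D^0\|_*,
\]
where the supremum is over families of disjoint intervals.

\begin{lemma}\label{variation}
Let $0\le t\le T$. If $J$ is a subinterval of a cell, then $|\int_JD(E,0)\d E|\preceq1$. Moreover,
\[
A\preceq\sqrt T,\qquad\E A^2\preceq\sqrt T,\qquad\E\|D(\cdot,a)-D(\cdot,0)\|_*^2\preceq1+|a| .
\]
\end{lemma}
\begin{proof}
For $E\in J$ the point $\xi=x-v(E)t$ lies in an interval $[\xi_0,\xi_1]$ of length $\sqrt T$. By monotonicity,
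\[
h(\xi_1)-\gamma_y\sqrt T\le h(\xi)\le h(\xi_0)+\gamma_y\sqrt T .
\]
Integrating over $J$ and using \eqref{disc} gives the first claim, and with it $A\preceq\sqrt T$.

For the moments we use the Rademacher--Menshov argument. Every interval is a union of dyadic intervals, at most two from each generation $\mathcal G_j$. Therefore
\[
\|g\|_*\le C\sum_j\Bigl(\sum_{I\in\mathcal G_j}\Bigl|\int_Ig\d E\Bigr|^2\Bigr)^{1/2}.
\]
For $g=D(\cdot,a)-D(\cdot,0)$, each inner sum has expectation $\preceq|a|$ by Lemma \ref{moments}. The generations of length less than $\eta^4$ contribute $O(1)$, since $|g|\preceq1/\eta$. For $g=D^0$ we use dyadic blocks of cells instead. Parts of cells are dominated by whole cells because $D^0$ is constant on each. There are $O(\log T)$ generations, and each inner sum has expectation $\preceq\sqrt T$.
\end{proof}

\section{The phase shift produced by the gas}\label{sec:response}
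Fix $x\in\R$ and $t\in[0,T]$. All estimates in this section are uniform in $(x,t)$. We study the harmonic function
\[
U(z)=L(x,t;z)-L(x,0;z)-t\gamma(z)v(z)
\]
on the half disc $\mathcal D=\{|z-i\eta|<T^{10},\ y>\eta\}$. We identify the base of $\mathcal D$ with $[-T^{10},T^{10}]$. Let $\mathcal B$ be the part of the base where $\gamma\ge T^{-100}$.

\subsection{A nonlinear boundary value problem}
The next proposition says that the solitons of energy $E$ move along the level lines of $S(\cdot\,;E)$. It is a microscopic counterpart of the relation between height fields and free coordinates in generalized hydrodynamics \cite{HD}.

\begin{proposition}\label{BVP}
{\bf[1]} $|U|\preceq1$ on $\pa\mathcal D\setminus\mathcal B$.

\noindent{\bf[2]} There are measurable functions $a,e$ on the base, with $a=0$ off $\mathcal B$, such that
\[
U_y=\gamma_ya+D(E,a)+e,\qquad|\gamma a-U|\preceq1,\qquad\int_{\mathcal B}|e|\d E\le1,\qquad\int|e|\d E\le T^{40}.
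\]
\end{proposition}
\begin{proof}
[1] Consider first the line $y=\eta$. For $|E|\le R$ outside $\mathcal B$, the claim follows from Lemma \ref{basic}[5], Proposition \ref{initial} and $|v|\le C\lz$.

For $E\ge R$ we use the smoothness of the datum. Finitely many steps of the WKB expansion show that, for any $n$, its transfer matrices over a distance $s$ have logarithmic norm at most $C\log E+C_ns(E^{-n}+\eta E^{-1/2})$. Take $n=200/\eps$. Then $\gamma<T^{-100}$ for $E\ge R$, and Lemma \ref{basic}[5] gives
\[
|U|\le C\fl+C\eta T\sqrt E,\qquad E\ge R .
\]

Next let $\Re z\le0$ with $|z|$ large, and put $r=m+\kappa=O(1/|\kappa|)$. The Riccati equation gives
\[
\pa_t\log\psi=4\kappa^3+2qr-2\kappa r^2-\pa_x(2\kappa r+q).
\]
Applying $\M$ gives $\gamma v=4\Re\kappa^3+O(1/|\kappa|)$. Now average the same identity over $[x,x+T]$ and integrate in time. The increment of $\log\psi$ over $[0,t]$ varies by $O(T/|\kappa|)$ across this interval. Hence $|U|\le C(\fl+T/|\kappa|)$, which is $O(\fl)$ for $|z|\ge T^2$.

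Everywhere in $y\ge\eta$ we have $|U|\le CT\lz^{3/2}$. The difference between $U$ and the Poisson integral of its values on $y=\eta$ is therefore a multiple of $y-\eta$. That multiple is zero, by the bound on the imaginary axis. On the arc of $\mathcal D$, the segment $[-T^2,R]$ contributes $O(T^4\cdot T^2/T^{10})$ to the Poisson integral. The rest of the line contributes $O(\log T)$.

[2] The Herglotz functions $G$ and $Gmm_-$ are bounded at $z=i$, and their measures are supported in $\Sigma$. So the integrals of their imaginary parts over $[-K,K]$ are $O(K^2)$, and these imaginary parts are $O(\eta)$ for $E\le E_0-1$. By Lemma \ref{basic}[3],
\begin{equation}\label{crude}
\int|U_y|\d E\le CT^{31},\qquad|U_y|\le C\eta T^{11}\quad\text{for }E\le E_0-1 .
\end{equation}
Similarly $\int|D(E,0)|\d E\le T^2$. This settles the complement of $\mathcal B$, where we take $a=0$. It also settles $E<-R$, where $\gamma_y=O(\eta)$ and we take $a=U/\gamma$.

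Now let $E\in\mathcal B\cap[-R,R]$. By Proposition \ref{initial} and the bound on $S_t$,
\begin{equation}\label{slope}
S(\xi,t')=S(x,t)-\gamma(\xi-x)+O(T^{3/2}),\qquad\xi\in\R,\quad0\le t'\le T .
\end{equation}
Let $\zeta\ge0$ be a smooth function with integral $1$ and support in $[-1,1]$. For a level $s$ with $|s-S(x,t)|\le T$, put
\[
I(t')=-\int\zeta(S-s)\,S_yS_x\d\xi\qquad\text{at time }t'.
\]
This is an average of $S_y$ over the points where $|S-s|\le1$. By \eqref{slope} these points lie in the box $\mathcal Q=[x-T^{102},x+T^{102}]\times[0,T]$. Since $|S_xS_{ty}-S_tS_{xy}|=\frac14p^2|V_y|$, Stokes' theorem for the form $\zeta(S-s)S_y\d S$ and \eqref{Neumann} give
\[
|I(t)-I(0)|\le e_0(E):=CR\iint_{\mathcal Q}\bigl(\sqrt{\eta p_y}+\eta\bigr).
\]
We have $p_y=-2S_{xy}$. By Lemma \ref{basic}[4] and \eqref{slope}, at each time,
\[
\int_{x-T^{102}}^{x+T^{102}}p_y\d\xi\le2\int_{x-T^{102}}^{x+2T^{102}}\Im G\d\xi+\eta .
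\]
The Cauchy--Schwarz inequality now gives $\int_{\mathcal B\cap[-R,R]}e_0\d E\le\eta^{1/2}T^{105}$.

Put $\ell=3\log(1/\eta)$. Lemma \ref{basic}[4] and the monotonicity of $L_y$ show that
\[
I(t')\le L_y(\xi,t')\ \text{ if }S(\xi,t')\ge s+1,\qquad I(t')\ge L_y(\xi,t')-\eta\ \text{ if }S(\xi,t')\le s-1-\ell .
\]
Define $\xi_-<\xi_+$ by $S(\xi_\pm,0)=S(x,t)\mp(2+\ell)$. The choices $s=S(x,t)-1$ and $s=S(x,t)+1+\ell$ give
\[
L_y(\xi_+,0)-e_0-\eta\le L_y(x,t)\le L_y(\xi_-,0)+e_0+\eta .
\]
Let $\xi$ be the point of $[\xi_-,\xi_+]$ that minimizes $|L_y(x,t)-L_y(\xi,0)|$. The minimum is at most $e_0+\eta$. Define $a$ by $\xi=x-vt-a$. Since $|L(\xi,0)-L(x,t)|\le C\log T$, Proposition \ref{initial} gives $|\gamma a-U|\preceq1$. It also gives
\[
L_y(\xi,0)-L_y(x,0)=\gamma_y(vt+a)+D(E,a).
\]
So the equation holds with $|e|\le e_0+\eta+T\gamma|v_y|$. By \eqref{Neumann}, the last term has integral at most $\eta^{1/2}T^{102}$ over $\mathcal B\cap[-R,R]$.
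\end{proof}

For a function $g$ on the base, let $[g]_2=\sup\bigl(\sum_i|g(E_{i+1})-g(E_i)|^2\bigr)^{1/2}$ be its $2$-variation, the supremum being over increasing sequences.

\begin{lemma}\label{apriori}
There is a continuous function $W$ on the base, vanishing at its ends and off $\mathcal B$, such that $|U-W|\preceq1$ and $[W]_2\preceq A$.
\end{lemma}
\begin{proof}
Let $g$ be the compactly supported primitive of $D(\cdot,0)-D^0$. Lemma \ref{variation} and \eqref{disc} give $|g|\preceq1$ and $|g'|\preceq1/\eta$. Hence the harmonic function
\[
Q(z)=\frac1\pi\int\log|z-i\eta-E'|\,g'(E')\d E'
\]
satisfies $|Q|\preceq1$ in $\mathcal D$; integrate by parts where $|E'-E|>\eta$. On the base, $Q_y=g'$.

Let $s\preceq1$ exceed $\sup|Q|$ plus the bounds for $|U|$ and $|\gamma a-U|$ in Proposition \ref{BVP}. Put
\[
W=\operatorname{sgn}(U-Q)\,(|U-Q|-s)_+ .
\]
Then $W$ vanishes on $\pa\mathcal D\setminus\mathcal B$. Where $W\ne0$ on the base, $a$ has the sign of $W$. By \eqref{monotone},
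\begin{equation}\label{energy}
\|\nabla W\|_{L^2(\mathcal D)}^2=-\int W(U_y-g')\d E\le-\int W(D^0+e)\d E\le C(\log T)[W]_2\,A .
\end{equation}
In the last step, $\int WD^0$ is a Riemann--Stieltjes sum with one term for each cell. We used Young's inequality \cite{Young}: such a sum with $n$ terms is at most $C\log n$ times the product of the two $2$-variations.

Disjoint intervals of the base are diameters of disjoint half discs in $\mathcal D$. Apply Morrey's inequality with exponent $r=2+\eps/10^4$ in each, and then H\"older's inequality to the sum. This gives $[W]_2\preceq\|\nabla W\|_{L^r}$. Interpolating with the crude bound $\|\nabla W\|_{L^4}\le\eta^{-2}$ gives $[W]_2\preceq1+\|\nabla W\|_{L^2}$. Combined with \eqref{energy}, this proves the lemma.
\end{proof}

\subsection{The shift carried by one soliton}
On the base put $\rho=\gamma_y/\gamma$ and $\phi=1_{E<E_*}$. Harnack's inequality gives $0<\rho\le1/\eta$. Let $F$ minimize
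\[
\iint_{\mathcal D}|\nabla F|^2+\int\rho(F-\phi)^2\d E
\]
among functions vanishing on the arc. Then $F$ is harmonic and $0\le F\le1$. On the base,
\[
F_y=-\rho f,\qquad f:=\phi-F .
\]
The function $f$ does not depend on $(x,t)$. It plays the role, inside the gas, of the one soliton phase shift of \cite{BJT}.

\begin{lemma}\label{charge}
We have $|f|\le C\gamma$. Both $\int\rho|f|\d E$ and the flux of $F$ through the arc are at most $C$. The variation of $f$ on $[-R,R]$ is $\preceq1$. Finally, $1-F(i)\ge c>0$.
\end{lemma}
\begin{proof}
Cut $\mathcal D$ along the line $E=E_*$. On the base, $\gamma$ satisfies $g_y=\rho g$. So do $1-F$ in the left part and $F$ in the right part. We have $\gamma\ge c$ on the cut and on the left part of the arc, while $F=0$ on the arc. The maximum principle gives $|f|\le C\gamma$.

Consequently $\int_{E<E_*}\rho f\d E\le C\mu((-\infty,E_*))\le C$. By the divergence theorem this integral equals $\int_{E>E_*}\rho|f|\d E$ plus the absolute value of the flux through the arc.

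After even reflection, $F$ is the Green potential of $2\rho f\d E$ in a disc. On $[-R,R]$, its derivative $F_E$ is the Hilbert transform of $\rho f$, up to sign and a bounded term. With $r=1+\eps/10^3$ we have $\|\rho f\|_{L^r}\preceq1$. The theorem of M.~Riesz gives the bound on the variation.

Suppose that $F(i)\to1$ along a sequence of values of $T$. Then $F\to1$ in the upper half plane, by Harnack's inequality. Take a nonnegative $\zeta\in C_c^\infty(\{E>E_*\})$, independent of $y$ near the real axis, with $\int\zeta\d N>0$. Green's formula gives
\[
\int\zeta\gamma_y\d E=-\iint_{\mathcal D}(1-F)(\gamma\Delta\zeta+2\nabla\zeta\cdot\nabla\gamma).
\]
The left side tends to $\pi\int\zeta\d N$. The right side tends to $0$ by dominated convergence, a contradiction.
\end{proof}

\subsection{Linear response}
For all $(x,t)\in\R^2$ put
\[
Z(x,t)=\int_{-R}^Rf(E)\,h\bigl(x-v(E)t;E\bigr)\d E .
\]

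\begin{theorem}\label{response}
There is a constant $\omega$, depending on $T$, such that
\[
\E\bigl|\vartheta(x,t)-\vartheta(x,0)-\omega t+Z(x,t)\bigr|\preceq T^{1/5}.
\]
Moreover $\E|Z|\preceq T^{1/4}$.
\end{theorem}
\begin{proof}
Since $f$ has variation $\preceq1$, \eqref{disc} gives $|Z-\int fD(E,0)\d E|\preceq1$. By Lemma \ref{variation}, $|Z|\preceq A$. This proves the last claim.

Green's formula for $F$ and $U$ shows that $\int\phi U_y\d E$ and $\int f(U_y-\rho U)\d E$ differ by $\preceq1$. Here the term from the arc is controlled by Proposition \ref{BVP}[1] and Lemma \ref{charge}. By Proposition \ref{BVP}[2],
\[
U_y-\rho U=D(E,a)+\rho(\gamma a-U)+e .
\]
The last two terms contribute $\preceq1$, because $\int\rho|f|\d E\le C$ and $|f|\le CT^{-100}$ off $\mathcal B$. Put $\omega=-\int_{E_0-1}^{E_*}(\gamma v)_y\d E$. By Lemma \ref{phase}[2] and \eqref{crude}, it remains to estimate
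\[
\mathcal R=\int_{-R}^Rf(E)\bigl[D(E,a(E))-D(E,0)\bigr]\d E .
\]

Let $M=T^{1/20}$ and $\gamma^+=\max\{\gamma,T^{-100}\}$. Let $A_1$ be the least power of $2$ that is at least $A+[W]_2$. By Lemma \ref{apriori} and Proposition \ref{BVP},
\[
A_1\preceq A,\qquad|W|\le A_1,\qquad|\gamma^+a-W|\preceq1 .
\]
Divide each of $[-R,E_*]$ and $[E_*,R]$ into intervals from left to right, as follows. At the left end of a new interval $I$, let $\tau$ be the power of $2$ with $\tau\le\gamma^+<2\tau$. End $I$ as soon as
\[
\int_I\bigl(|\mathrm d\gamma|+|\mathrm df|\bigr)=\tau/M\qquad\text{or}\qquad\osc_IW=A_1/M .
\]
There are $O(\log T)$ possible values of $\tau$, all $\preceq1$. The number of intervals with a given $\tau$ is $\preceq M/\tau+M^2\preceq M^2/\tau$.

On such an interval $f$ has one sign, and its supremum and variation are at most $C\tau$. Also $a_-\le a\le a_+$ there, for constants
\[
a_\pm=\frac{j_\pm A_1}{M\tau},\qquad j_\pm\in\Z,\quad|j_\pm|\le CM,\quad j_+-j_-\le C .
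\]
By \eqref{monotone},
\[
D(E,a_-)-\gamma_y(a_+-a_-)\le D(E,a)\le D(E,a_+)+\gamma_y(a_+-a_-).
\]
After an integration by parts, the contribution of $I$ to $|\mathcal R|$ is therefore at most
\[
\frac{CA_1}M\mu(I)+C\tau\sum_\pm\sup_{I'\subset I}\Bigl|\int_{I'}\bigl[D(E,a_\pm)-D(E,0)\bigr]\d E\Bigr| .
\]
Define
\[
\mathcal S^2=\sum_{A',\tau}\ \sum_{|j|\le CM}\frac\tau{A'M}\Bigl\|D\Bigl(\cdot,\frac{jA'}{M\tau}\Bigr)-D(\cdot,0)\Bigr\|_*^2 ,
\]
where $A'$ runs over the powers of $2$ in $[T^{1/4},T]$ and $\tau$ over all its possible values. Lemma \ref{variation} gives $\E\mathcal S^2\preceq1$. Sum over the intervals, using the Cauchy--Schwarz inequality for each $\tau$:
\[
|\mathcal R|\preceq\frac AM+\sum_\tau\tau\Bigl(\frac{M^2}\tau\Bigr)^{1/2}\Bigl(\frac{AM}\tau\Bigr)^{1/2}\mathcal S\preceq\frac AM+M^{3/2}A^{1/2}\mathcal S .
\]
The right side is quasi-periodic in $x$. Its expectation is $\preceq T^{1/4}/M+M^{3/2}T^{1/8}=2T^{1/5}$.
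\end{proof}

\section{Lattice points near a curve}\label{sec:lower}
The regularity of the edge has not been used so far. We now use it to find many solitons that arrive at nearly the same point at the same time. They come from a lattice line tangent to the curve described in the introduction, an idea that goes back to Jarn\'{\i}k \cite{Jarnik}.

\begin{theorem}\label{lower}
If $E_0$ is regular, then $\E|Z|\succeq T^{1/4}$.
\end{theorem}
\begin{proof}
\emph{Step 1: regularity near the edge.} Let $\sigma=T^{-\eps}$, and define
\[
\mathcal I=[E_0+\sigma^5,E_0+\sigma],\qquad\mathcal I'=[E_0+2\sigma^5,E_0+\sigma/2].
\]
Split the integral in \eqref{Thouless} with the cutoff $\chi((E-E_0)/2\sigma)$. In the part near $E_0$, replace $N$ by the main term of Definition \ref{regular}(b), which is $\sqrt{E-E_0}$ times a smooth function. At height $\eta$ this changes $\gamma$ and its derivatives by $O(T^{-\infty})$. The other part is analytic at distance less than $\sigma$ from $\mathcal I$. It follows that $\gamma$ and $\gamma_y$ have $C^3$ norms $\preceq1$ on $\mathcal I$. Using $N(E)\le C\sqrt{E-E_0}$, it also follows that $\gamma$ is within $o(1)$ of the positive number $\gamma(E_0+i0)$ there. By \eqref{twist}, $4\le-v_E\le C$ on $\mathcal I$.

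The harmonic function $1-F$ satisfies $g_y=\rho g$ on $\mathcal I$. By Schauder's estimates its $C^2$ norm is $\preceq1$ in a neighbourhood of $\mathcal I'$ of size $\sigma^5/2$. Lemma \ref{charge} and Harnack's inequality give $1-F(E+i\eta+is)\ge cs$ for $0<s\le1$. By Taylor's formula, $cs\le f(E)(1+\rho s)+T^{C\eps}s^2$ for $0<s<\sigma^5/2$. Hence
\[
f\succeq1\quad\text{on }\mathcal I'.
\]

The harmonic function $\gamma v$ satisfies the same boundary condition, up to the term $\gamma v_y$. By \eqref{Neumann} this term is $O(T^{-400})$ on $\mathcal I$. Compare $\gamma v$ with the solution of the homogeneous condition in $\mathcal I\times[\eta,1]$ that has the same values on the other three sides. By the maximum principle they differ by $O(T^{-400})$. So $v=v^*+O(T^{-400})$ on $\mathcal I'$, where $\|v^*\|_{C^2}\preceq1$. Taking difference quotients gives $3\le-v^*_E\le C$. For $\sigma^2/2\le|\theta|\le2\sigma$ the function $g=v^*\circ\mathcal E$ therefore satisfies
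\begin{equation}\label{curve}
c\le-g'(\theta)/\theta\le C,\qquad|g''(\theta)|\preceq1 .
\end{equation}

\emph{Step 2: a tangent lattice line.} For a convergent $l'/l$ of $\alpha$ put $\delta=2\pi(l\alpha-l')$. By \eqref{Roth}, $|\delta|=l^{-1+o(1)}$, and consecutive values of $l/|\delta|$ have ratio $l^{o(1)}$. So we can choose a convergent with
\[
T\sigma^{7/4}\le2\pi l/|\delta|\le T\sigma^{5/4}.
\]
Both $l$ and $1/|\delta|$ are then $T^{1/2+O(\eps)}$. Fix $t_0\in[T/3,2T/3]$. By \eqref{curve} there is $\theta_*$ with $\sigma^2\le|\theta_*|\le\sigma$ and
\begin{equation}\label{tangent}
2\pi l+t_0g'(\theta_*)\delta=0 .
\end{equation}
Put
\[
v_0=g(\theta_*),\qquad B=T^{C_1\eps},\qquad w=T^{1/2}/B,\qquad d=T^{-1/4}/B .
\]
The large constant $C_1$ is fixed at the end of Step 3. Until then the exponents implied by $\preceq$ do not depend on it.

Let $\theta_j=\theta_0+2\pi j\alpha\in\T$. By \eqref{Roth}, indices $j_0$ with $|\theta_{j_0}-\theta_*|\le|\delta|$ occur with gaps $\preceq\sqrt T$. By \eqref{tangent}, so do the points
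\[
x_{j_0}=2\pi j_0+t_0v_0+t_0g'(\theta_*)(\theta_{j_0}-\theta_*).
\]
For such a $j_0$, consider the sites $j=j_0+il$, where $i\in\Z$ and $|i|\le d/(2|\delta|)$. There are $\succeq d\sqrt T$ of them, and $\theta_j=\theta_{j_0}+i\delta$. By \eqref{curve}, \eqref{tangent} and $Td^2=w/B$,
\begin{equation}\label{aligned}
|2\pi j+t_0g(\theta_j)-x_{j_0}|\le w/4,\qquad|g(\theta_j)-v_0|\le d/2 .
\end{equation}

\emph{Step 3: the excess of solitons.} Define
\[
Z_1(x,t)=\int f(E)\,\chi\Bigl(\frac{v(E)-v_0}d\Bigr)h(x-v(E)t;E)\d E .
\]
Since $v$ is monotone on all of $[-R,R]$, the integrand is supported in an interval $I\subset\mathcal I'$ of length at most $d$. This interval meets $\preceq d\sqrt T$ cells. Lemmas \ref{variation} and \ref{charge}, with \eqref{disc}, give $|Z_1(\cdot,t_0)|\preceq d\sqrt T$. Now put
\begin{align*}
\Xi(x)&=-\int\chi\Bigl(\frac{x'-x}w\Bigr)\pa_{x'}Z_1(x',t_0)\d x'\\
&=\iint f\,\chi\Bigl(\frac{v-v_0}d\Bigr)\chi\Bigl(\frac{\xi+vt_0-x}w\Bigr)\bigl(\Im G(\xi,0;E)-\gamma_y\bigr)\d\xi\d E .
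\end{align*}
The term $\gamma_y$ contributes at most $4w\mu(I)\preceq d\sqrt T/B$ in absolute value.

The term $\Im G$ has a nonnegative integrand. For each site $j$ of Step 2, translate $\varphi_{\theta_j}$ by $2\pi j$ to obtain a function $\varphi$. It is supported within $2\sigma^{-2}$ of $2\pi j$, and $\|(H(0)-\mathcal E(\theta_j))\varphi\|_{H^{-1}}=O(T^{-\infty})$. For $|E-\mathcal E(\theta_j)|\le\eta$ it follows that
\[
\int_{|\xi-2\pi j|\le2\sigma^{-2}}\Im G\d\xi\ge\Im\bigl(\varphi,(H(0)-E-i\eta)^{-1}\varphi\bigr)\ge\frac1{3\eta}.
\]
These energy intervals are disjoint for different $j$. If $|x-x_{j_0}|\le w/2$, then by \eqref{aligned} both cutoffs equal $1$ on each of the corresponding rectangles in $(\xi,E)$. So the term $\Im G$ contributes $\succeq d\sqrt T$.

Let $\Xi^{\rm low}$ be obtained from $\Xi$ by the Fourier multiplier $\chi(Bwk)$. This multiplier turns $\pa_xZ_1$ into a function bounded by $C\sup|Z_1|/(Bw)$, so $|\Xi^{\rm low}|\preceq d\sqrt T/B$. Fix $C_1$ so large that both terms with the factor $1/B$ are negligible. Then $\Xi-\Xi^{\rm low}\succeq d\sqrt T$ on all the intervals $|x-x_{j_0}|\le w/2$. Absorbing $B$ into the notation, we obtain
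\begin{equation}\label{excess}
\Av|\Xi-\Xi^{\rm low}|\succeq T^{1/4}.
\end{equation}

\emph{Step 4: filtering by velocity.} The function $Z$ is a superposition of the plane waves $e^{i(kx-\Omega t)}$ with $\Omega=kv(E)$. Hence $\Xi-\Xi^{\rm low}=(K*Z)(\cdot,t_0)$, where the kernel $K$ on $\R^2$ has the multiplier
\[
\mathfrak m\Bigl(wk,\frac{w(\Omega-v_0k)}d\Bigr),\qquad\mathfrak m(k',\Omega')=-ik'\hat\chi(k')\bigl(1-\chi(Bk')\bigr)\chi(\Omega'/k').
\]
The derivatives of $\mathfrak m$ of order $n$ are $O(B^n)$ in $L^1$. So its inverse Fourier transform is $O((1+|X|/B)^{-n})$ for every $n$. Therefore $\|K\|_{L^1}\le CB^2$. The time scale of $K$ is $Bw/d=BT^{3/4}$, so the part of $K$ in $|t|\ge T/3$ has mass $O(T^{-\infty})$. Also $|Z|\le\eta^{-2}$ on $\R^2$. By \eqref{excess},
\[
T^{1/4}\preceq\int_{|t|\le T/3}\|K(\cdot,t)\|_{L^1}\Av|Z(\cdot,t_0-t)|\d t .
\]
The kernel $K$ depends on $t_0$ only through $v_0$, and $\|K(\cdot,t)\|_{L^1}$ does not depend on $v_0$. Averaging over $t_0\in[T/3,2T/3]$ proves the theorem.
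\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts {\bf[1]} and {\bf[2]}]
The function $Z(\cdot,t)$ has mean zero, so
\[
\tfrac12\Av|Z|\le\inf_c\Av|Z-c|\le\Av|Z| .
\]
Theorems \ref{response} and \ref{lower} now give $T^{1/4}\preceq T^{-1}\int_0^T\mathcal W\d t\preceq T^{1/4}$. Since $\eps$ is arbitrary, [1] follows.

The continuous function $\mathcal W$ vanishes at $0$. By [1], on $[0,T]$ it takes all integer values up to $T^{1/4-o(1)}$. By Lemma \ref{phase}[1], the corresponding profiles are at mutual distance at least $\delta_0$. So the orbit is not precompact in $L^\infty(\R)$, whereas either form of almost periodicity in [2] would make it precompact.
\end{proof}

\appendix
\section{The sum of two cosines}\label{app}
We prove Theorem \ref{main}[3] for $H_\theta=-\pa_x^2-\lambda\cos x-\cos(\alpha x+\theta)$. The multiscale picture near the bottom of the spectrum is familiar from \cite{FSW,Bjerklov}, but we give a direct proof of the statement we need. In this appendix energies are not shifted by $i\eta$, constants $c,C$ depend only on $\alpha$, and $\theta_j=\theta+2\pi j\alpha$ is represented in $(-\pi,\pi]$.

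\subsection{Reduction to a Jacobi matrix}
Let $e_\lambda$ and $\varphi^0$ be the lowest Dirichlet eigenvalue and eigenfunction of $-\pa_x^2-\lambda\cos x$ on $[-2\pi,2\pi]$. Normalize $\varphi^0(0)=1$ and put $\nu=\|\varphi^0\|^2$. Let $H^D$ be $H_\theta$ with Dirichlet conditions at all points of $2\pi\Z$. By the harmonic approximation, as $\lambda\to\infty$, we have $H^D\ge e_\lambda+c\sqrt\lambda$ and $(\varphi^0)^2/\nu\to\delta_0$. By Agmon's estimate, $(\varphi^0)'(\pm2\pi)/\nu\to0$.

Let $|E-e_\lambda|\le10$ and $|\Im\theta|\le1$. Put $\mathsf p=e_\lambda-E-\cos(\alpha x+\theta)$ and
\[
\varphi_j^0=\varphi^0(\cdot-2\pi j),\qquad\varphi_j=\varphi_j^0-(H^D-E)^{-1}\mathsf p\varphi_j^0 .
\]
Then $\varphi_j(2\pi i)=\delta_{ij}$, and $\varphi_j$ solves the eigenvalue equation between these points. Thus
\[
(H_\theta-E)\varphi_j=\nu\sum_iJ_{ij}\,\delta_{2\pi i}
\]
for a symmetric tridiagonal matrix $J(\theta,E)$. We have $\nu J_{ij}=\nu J^0_{ij}+\int\mathsf p\,\varphi_i^0\varphi_j$, where $J^0_{jj}=0$ and $J^0_{j,j+1}\to0$. Hence $J_{jj}=b(\theta_j,E)$ and $J_{j,j+1}=-a(\theta_j,E)$, where $a,b$ are analytic and
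\begin{equation}\label{ab}
|b(\theta,E)-(e_\lambda-E-\cos\theta)|+|a(\theta,E)|\le\epsilon_\lambda,\qquad\epsilon_\lambda\to0 .
\end{equation}
The reflection $x\mapsto-x$ corresponds to $(j,\theta)\mapsto(-j,-\theta)$.

For real parameters $a\ne0$, and the quadratic form of $H_\theta-E$ is the direct sum of $\nu J$ and the positive form $H^D-E$. So on a box with endpoints in $2\pi\Z$, the number of Dirichlet eigenvalues below $E$ is the number of negative eigenvalues of the corresponding block of $J$. By \eqref{ab}, $|E_0-e_\lambda|\le2$, and $N=1/2\pi$ on $[e_\lambda+2,e_\lambda+8]$. This provides the gap. Note also that $J(\theta,E_0)\ge0$ for all $\theta$, and that $-\pa_EJ\ge1/2$ by Cauchy's estimates.

\subsection{Positivity away from resonant sites}
By \eqref{Roth}, among $n$ consecutive sites at most $1+Cn\sqrt r$ satisfy $|\theta_j|\le r$. Ordering the $|\theta_j|$ by size, we obtain for every interval $\Lambda\subset\Z$
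\begin{equation}\label{product}
\prod_{j\in\Lambda}|\theta_j|\ge e^{-C|\Lambda|}\min_{j\in\Lambda}|\theta_j| .
\end{equation}

\begin{lemma}\label{positive}
Let $\lambda$ be large and $c_0=1/20$. If $\Lambda$ is a finite interval with $r=\min_\Lambda|\theta_j|>0$, and $E_0\le E\le E_0+c_0r^2$, then $J_\Lambda>0$ and $\det J_\Lambda\ge\prod_{j\in\Lambda}c_0\theta_j^2$.
\end{lemma}
\begin{proof}
We use induction on $n=|\Lambda|$. After a translation, $\Lambda=[-n_-,n_+]$ and $|\theta|=r$. The inductive hypothesis applies to the two sides of the site $0$. So it suffices to show that the Schur complement $\mathsf s$ at that site is at least $c_0r^2$. Telescoping the two continued fractions gives
\[
\mathsf s=b(\theta,E)-\sum_{l=1}^{n_+}t_l(\theta,E)-\sum_{l=1}^{n_-}t_l(-\theta,E),\qquad
t_l=\frac{\prod_{j=0}^{l-1}a(\theta_j,E)^2}{\det J_{[1,l]}\det J_{[1,l-1]}} .
\]
By the inductive hypothesis and \eqref{product}, each term in these sums lies between $0$ and $(C\epsilon_\lambda)^{2l}r^{-4}$.

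At $\theta=0$ the sites $1,\dots,l$ have $|\theta_j|\ge cl^{-2}$. For $l<n$ the inductive hypothesis and $-\pa_EJ\ge1/2$ give $J_{[1,l]}(0,E_0)\ge cl^{-4}$. Let $\rho_l=c_1l^{-4}$ with $c_1$ small. On the complex polydisc $|\theta|,|E-E_0|\le3\rho_l$, the modulus of $\det J_{[1,l]}$ is then at least $2^{-l}$ times its value at the centre, and likewise for $J_{[1,l-1]}$. So $t_l$ is analytic there, with $|t_l|\le(C\epsilon_\lambda)^{2l}$, and $t_l\ge0$ at real points. Put
\[
\tilde t_l=\chi(\theta/\rho_l)\,\chi((E-E_0)/\rho_l)\,t_l,\qquad
\beta_n(\theta,E)=b(\theta,E)-\sum_{l<n}\bigl(\tilde t_l(\theta,E)+\tilde t_l(-\theta,E)\bigr).
\]
The function $\beta_n$ is even in $\theta$, and is within $C\epsilon_\lambda$ of $e_\lambda-E-\cos\theta$ in $C^2$. Also $\beta_n(0,E_0)\ge0$, because it is a Schur complement of the nonnegative matrix $J_{[1-n,n-1]}(0,E_0)$.

Return to the given point $(\theta,E)$. If $r\le\rho_l$, then $t_l=\tilde t_l$. Otherwise each term $t_l$ occurring in $\mathsf s$ is at most $(C\epsilon_\lambda)^{2l}\rho_l^{-6}r^2$. Using $1-\cos\theta\ge\theta^2/5$, we get
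\[
\mathsf s\ge\beta_n(\theta,E)-C\epsilon_\lambda r^2\ge\bigl(\tfrac15-c_0-C\epsilon_\lambda\bigr)r^2\ge c_0r^2 .\qedhere
\]
\end{proof}

\subsection{Regularity of the edge}
The solution at energy $E_0$ with values $0$ and $1$ at $x=0$ and $x=2\pi$ takes the value $\det J_{[1,n]}/\prod_{j=1}^na(\theta_j,E_0)$ at $2\pi(n+1)$. By Lemma \ref{positive} and \eqref{product}, its modulus is at least $(C\epsilon_\lambda)^{-n}\min_{1\le j\le n}\theta_j^2$. For almost every $\theta$ this grows exponentially. Hence $\gamma(E_0)>0$.

The functions $\beta_n$ converge in $C^\infty$ to a function $\beta$. Let $r$ be small and $E=E_0+c_0r^2$. Eliminate all sites with $|\theta_j|>r$; by Lemma \ref{positive} they form positive blocks. The remaining sites are at least $cr^{-1/2}$ apart. The Schur complement on them is a Jacobi matrix. Its off-diagonal entries have the form $\pm\prod a/\det J_\Lambda$ and are $O(r^\infty)$. Its diagonal entries are $\beta(\theta_j,E)+O(r^\infty)$. Indeed, the terms $t_l$ with $\rho_l\ge r$ are present and equal $\tilde t_l$, and the other terms sum to $O(r^\infty)$.

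If $\beta(0,E_0)$ were positive, this matrix would be positive for small $r$, contradicting $E_0\in\Sigma$. So $\beta(0,E_0)=0$. The equation $\beta(\theta,\mathcal E(\theta))=0$ defines a smooth even function with $\mathcal E(0)=E_0$ and $\mathcal E''(0)=1+O(\epsilon_\lambda)$. Counting negative eigenvalues of the Schur complement in large boxes, and using the equidistribution of $\theta_j$, gives Definition \ref{regular}(b).

Finally let $\theta\ne0$ be small, $E=\mathcal E(\theta)$ and $l=\lfloor|\theta|^{-1/5}\rfloor$. Take the vector $\mathbf v$ supported in $[-l,l]$ with $\mathbf v_0=1$ and $(J\mathbf v)_j=0$ for $0<|j|\le l$. Then
\[
(J\mathbf v)_0=\beta_{l+1}(\theta,E)=O(|\theta|^\infty).
\]
The entries $(J\mathbf v)_{\pm(l+1)}$ have the form $\pm\prod a/\det J_\Lambda$, and are also $O(|\theta|^\infty)$. The function $\sum_j\mathbf v_j\varphi_j$ equals $\varphi_0+\mathbf v_1\varphi_1$ on $[0,2\pi]$, so its $L^2$ norm is bounded below uniformly in $\theta$. After normalization it satisfies Definition \ref{regular}(a). This completes the proof of Theorem \ref{main}.\qed

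\begin{thebibliography}{99}
\bibitem{Agg} A. Aggarwal, Effective velocities in the Toda lattice, arXiv:2503.11407.
\bibitem{AN} A. Aggarwal, M. Nicoletti, Fluctuations for the Toda lattice, arXiv:2604.14346; Hydrodynamic limit of the Toda lattice, arXiv:2611.23805.
\bibitem{BJT} M. Bertola, R. Jenkins, A. Tovbis, Partial degeneration of finite gap solutions to the Korteweg--de Vries equation: soliton gas and scattering on elliptic backgrounds, Nonlinearity 36 (2023).
\bibitem{BDGL} I. Binder, D. Damanik, M. Goldstein, M. Luki\'c, Almost periodicity in time of solutions of the KdV equation, Duke Math. J. 167 (2018).
\bibitem{Bjerklov} K. Bjerkl\"ov, Positive Lyapunov exponent and minimality for the continuous 1-d quasi-periodic Schr\"odinger equation with two basic frequencies, Ann. Henri Poincar\'e 8 (2007).
\bibitem{Bourgain} J. Bourgain, Green's Function Estimates for Lattice Schr\"odinger Operators and Applications, Ann. of Math. Stud. 158, Princeton, 2005.
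\bibitem{CKV} A. Chapouto, R. Killip, M. Vi\c san, Bounded solutions of KdV: uniqueness and the loss of almost periodicity, Duke Math. J. 173 (2024).
\bibitem{DLS} D. Damanik, L. Li, N. Strungaru, Almost periodicity properties arising from the Sodin--Yuditskii theory, arXiv:2610.36403.
\bibitem{DLVY} D. Damanik, M. Luki\'c, A. Volberg, P. Yuditskii, The Deift conjecture: a program to construct a counterexample, arXiv:2111.09345.
\bibitem{Deift} P. Deift, Some open problems in random matrix theory and the theory of integrable systems, Contemp. Math. 458 (2008); II, SIGMA 13 (2017).
\bibitem{DS} E. I. Dinaburg, Ya. G. Sinai, The one-dimensional Schr\"odinger equation with a quasiperiodic potential, Funct. Anal. Appl. 9 (1975).
\bibitem{Doyon} B. Doyon, Where solitons are in a KdV soliton gas, arXiv:2605.18093.
\bibitem{Egorova} I. E. Egorova, The Cauchy problem for the KdV equation with almost periodic initial data whose spectrum is nowhere dense, Adv. Soviet Math. 19 (1994).
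\bibitem{EVY} B. Eichinger, T. VandenBoom, P. Yuditskii, KdV hierarchy via Abelian coverings and operator identities, Trans. Amer. Math. Soc. Ser. B 6 (2019).
\bibitem{El} G. A. El, The thermodynamic limit of the Whitham equations, Phys. Lett. A 311 (2003).
\bibitem{FSW} J. Fr\"ohlich, T. Spencer, P. Wittwer, Localization for a class of one dimensional quasi-periodic Schr\"odinger operators, Comm. Math. Phys. 132 (1990).
\bibitem{Gallagher} P. X. Gallagher, A large sieve density estimate near $\sigma=1$, Invent. Math. 11 (1970).
\bibitem{GS} F. Gesztesy, B. Simon, The xi function, Acta Math. 176 (1996).
\bibitem{HD} F. H\"ubner, B. Doyon, Existence and uniqueness of solutions to the generalized hydrodynamics equation, arXiv:2411.04922.
\bibitem{Jarnik} V. Jarn\'{\i}k, \"Uber die Gitterpunkte auf konvexen Kurven, Math. Z. 24 (1926).
\bibitem{JM} R. Johnson, J. Moser, The rotation number for almost periodic potentials, Comm. Math. Phys. 84 (1982).
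\bibitem{Kendall} D. G. Kendall, On the number of lattice points inside a random oval, Quart. J. Math. 19 (1948).
\bibitem{KV} R. Killip, M. Vi\c san, KdV is well-posed in $H^{-1}$, Ann. of Math. 190 (2019).
\bibitem{Kotani} S. Kotani, Construction of KdV flow: a unified approach, Peking Math. J. 6 (2023).
\bibitem{KotaniRem} S. Kotani, Support theorems for random Schr\"odinger operators, Comm. Math. Phys. 97 (1985); C. Remling, The absolutely continuous spectrum of one-dimensional Schr\"odinger operators, Math. Phys. Anal. Geom. 10 (2007).
\bibitem{MT} H. P. McKean, E. Trubowitz, Hill's operator and hyperelliptic function theory in the presence of infinitely many branch points, Comm. Pure Appl. Math. 29 (1976).
\bibitem{MLT} A. Mikikits-Leitner, G. Teschl, Long-time asymptotics of perturbed finite-gap Korteweg--de Vries solutions, J. Anal. Math. 116 (2012).
\bibitem{Young} L. C. Young, An inequality of the H\"older type, connected with Stieltjes integration, Acta Math. 67 (1936).
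\bibitem{Zakharov} V. E. Zakharov, Kinetic equation for solitons, Sov. Phys. JETP 33 (1971).
\end{thebibliography}
\end{document}
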